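\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\dimaff}{dim_{aff}}
\DeclareMathOperator{\dist}{dist}

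\begin{document}

\title[Positive volume of box-like self-affine sets]{Positive volume of box-like self-affine sets and square-integrable self-affine measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a proximal planar box-like self-affine set with algebraic parameters and no projective exact overlaps has positive area when its affinity dimension exceeds two, and non-empty interior when it exceeds four. The corresponding statement holds in every dimension. It follows from a criterion for a homogeneous self-affine measure with algebraic parameters to have a density in $L^2$. The criterion applies to every contracting matrix, permits exact overlaps, and is necessary and sufficient outside a critical case. If the eigenvalues satisfy an arithmetic condition, the translations may be arbitrary real vectors.
\end{abstract}

\maketitle

\section{Introduction}

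Let $X\subset\R^d$ be the attractor of invertible affine contractions $\fii_i(x)=A_ix+v_i$, $1\le i\le N$. Its affinity dimension $\dimaff(X)$ exceeds $d$ exactly when $\sum_i|\det A_i|>1$, and $X$ is Lebesgue-null when this sum is less than one. For almost every choice of translations, and matrices of norm less than $1/2$, two things are known. The Hausdorff dimension of $X$ is $\min\{d,\dimaff(X)\}$, by Falconer \cite{Fal} and Solomyak \cite{Sol98}, and $X$ has positive volume if $\dimaff(X)>d$, by Jordan--Pollicott--Simon \cite{JPS}.

The first statement has been proved for large classes of explicit systems. This paper does the same for the second statement in the box-like class.

\subsection{Setting and previous results}

For a word $w=i_1\cdots i_n$, write $\fii_w=\fii_{i_1}\circ\cdots\circ\fii_{i_n}$ and let $A_w$ be its linear part. We call $X$ \emph{box-like} if, in some basis of $\C^d$, every $A_i$ is the product of a diagonal matrix and a permutation matrix. We call such an $X$ \emph{regular} if some $A_w$ is diagonal and no ratio of two of its diagonal entries is a root of unity. We say that $X$ has \emph{no projective exact overlaps} if $\fii_w(0)$ and $\fii_{w'}(0)$ differ in every coordinate whenever $w\ne w'$ have equal length and $A_w=A_{w'}$ is diagonal.

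For the standard basis of the plane these are the box-like sets of Fraser \cite{Fra}, and the proximal ones are regular. Our overlap condition follows from the one in \cite{KPST}, which asks that the $2N$ maps induced on the axes generate a free semigroup.

\begin{theorem}[K\"aenm\"aki--Prokaj--Simon--Troscheit \cite{KPST}]\label{thm:kpst}
A proximal planar box-like set with rotations and with exponentially separated projective system has Hausdorff dimension $\min\{2,\dimaff(X)\}$.
\end{theorem}

The exact overlaps conjecture on the line was proved by Kittle--Kogler \cite{KK} and OpenAI \cite{OAI}. Rapaport \cite{Rap} then proved it for diagonal self-affine sets. As explained in \cite{KPST}, this allows exponential separation in Theorem~\ref{thm:kpst} to be replaced by freeness. None of these results decides whether a set of full dimension has positive volume.

For non-conformal systems, results on volume and interior have mostly concerned typical parameters; see Shmerkin \cite{Shm06}, Solomyak \cite{Sol22} and Feng--Feng \cite{FF}. Explicit results, such as those of Hare--Sidorov \cite{HS}, require weak contraction. For self-similar measures, explicit absolutely continuous examples are due to Garsia \cite{Gar}, Varj\'u \cite{Var} and Kittle--Kogler \cite{KKac}, among others. In December 2026, absolute continuity was announced for rational Bernoulli convolutions and for algebraic ones above the entropy threshold \cite{Ban,Kog,Zha,Alg}. We claim no novelty for Bernoulli convolutions. We have not compared the methods of these four preprints with ours, and we do not use them.

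\subsection{Main results}

\begin{maintheorem}\label{thm:A}
Let $X\subset\R^d$ be a regular box-like self-affine set with no projective exact overlaps. Suppose that one of the following holds:
\begin{enumerate}
\item all entries of the $A_i$ and the $v_i$ are algebraic;
\item the entries of the $A_i$ are rational, and in lowest terms their numerators are all divisible by one prime.
\end{enumerate}
If $\dimaff(X)>d$, then $X$ has positive Lebesgue measure. If $\dimaff(X)>2d$, then $X$ has non-empty interior.
\end{maintheorem}

The threshold $d$ cannot be lowered. The threshold $2d$ is the one obtained in \cite{FF} for commuting matrices and almost every translation. In case (2) the translations are arbitrary real vectors.

We deduce Theorem~\ref{thm:A} from a result in which the matrix has no special form. Let $A\in\mathrm{GL}_d(\R)$ have spectral radius less than one. Let $T_0,T_1,\ldots$ be independent with a common finitely supported law $p$ on $\R^d$, whose atoms we call \emph{digits}. The law $\nu$ of $\sum_{n\ge0}A^nT_n$ is a \emph{homogeneous self-affine measure}. Put $S_n=\sum_{0\le i<n}A^iT_i$ and let $S_n'$ be an independent copy. If $V\subsetneq\R^d$ is a subspace with $A^nV=V$, let $\Delta_n(V)$ be the absolute determinant of $A^n$ on $\R^d/V$. Define
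\[
 \varrho=\sup_{n,V}\biggl(\frac{\PP(S_n-S_n'\in V)}{\Delta_n(V)}\biggr)^{1/n},
\]
where the supremum is over all such pairs. This number involves only determinants and exact overlaps.

\begin{maintheorem}\label{thm:B}
Let $A$ have algebraic entries, and suppose that one of the following holds:
\begin{enumerate}
\item[(i)] the digits have algebraic coordinates;
\item[(ii)] every eigenvalue of $A$ has a Galois conjugate of absolute value less than one which is either $p$-adic, or complex and not an eigenvalue of $A$.
\end{enumerate}
If $\varrho<1$, then $\nu$ has a density in $L^2(\R^d)$. If $\varrho>1$, then it does not.
\end{maintheorem}

The matrix may have Jordan blocks, rotations and repeated eigenvalues. Under (i), its eigenvalues may be reciprocals of integers, Pisot numbers or Salem numbers. If distinct digit words give distinct points in each quotient $\R^d/V$, then $\varrho=\sum_tp(t)^2/|\det A|$.

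\begin{example}
(a) The attractor of
\[
 \fii_1(x,y)=(\tfrac23x,\tfrac45y),\qquad \fii_2(x,y)=(1-\tfrac45y,\,1+\tfrac23x)
\]
has positive area. The determinants sum to $16/15$, and either coordinate of $\fii_w(0)$ modulo $2$ determines the first letter of $w$.

(b) The seven maps $(x,y)\mapsto(x/2+\sqrt k,\,y/3+\sqrt k)$, with $k\in\{1,2,3,5,6,7,10\}$, also have an attractor of positive area.

(c) Let $A$ be a $2\times2$ Jordan block with rational eigenvalue $\lambda\in(0,1)$, and let $p$ be uniform on $\{(0,0),(0,1)\}$. Then $\varrho=1/(2\lambda^2)$, so $\nu\in L^2$ if and only if $\lambda>2^{-1/2}$.
\end{example}

\subsection{Strategy of the proofs}

We first show that the $L^2$ norm of $\nu$ at scale $A^n$ grows subexponentially, even if a small proportion of the digits is deleted. This follows from an entropy inequality for arbitrary stationary digit processes, Theorem~\ref{thm:entropy}. It is related to the theorems of Shmerkin \cite{Shm19} and Jordan--Rapaport \cite{JR} on the line. Saturated subspaces come from Hochman \cite{Hoc}, and scales adapted to the matrix from Rapaport \cite{Rap23}. The idea of detecting hidden entropy through two-point alternatives in the distant past comes from \cite{KK,OAI,Rap}.

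We then pass from subexponential to bounded. As in the Erd\H os--Kahane argument \cite{PSS}, we code a frequency by a sequence of integer vectors. Choose a frequency with density proportional to $|\widehat\nu|^2$. It suffices to show that the entropy of its code is at most its mean \emph{cost} $-\log|\widehat\nu|^2$, up to a constant.

The code branches in two ways. If it leaves a continuation that would have been cheap for a long time, the Subspace Theorem forces a cost much larger than the entropy gained. This resembles the treatment of lacunary series by Corvaja--Zannier \cite{CZ}. For the remaining branchings we add many independent, randomly dilated copies of the frequency. Entropy and cost are almost additive under this operation, so any excess of entropy would violate the subexponential bound.

\subsection{Open questions}

We do not treat transcendental matrices or the critical case $\varrho=1$. We also fall short of the threshold that we expect for the interior.

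\begin{question}
In Theorem~\ref{thm:A}, does $\dimaff(X)>d$ imply that $X$ has non-empty interior? Does it imply positive volume without (1) or (2)?
\end{question}

\subsection{Organisation of the paper}

Section~\ref{sec:pre} collects standard tools. Section~\ref{sec:stat} proves the subexponential bound, and Section~\ref{sec:four} proves the main theorems.

\section{Preliminaries}\label{sec:pre}

\subsection{The matrix}

Until Section~\ref{sec:sets}, $A$ is as in Theorem~\ref{thm:B}. Put $\chi=-\log|\det A|$, and fix $P\in\Z[x]$ with $P(A)=0$ and $P(0)\ne0$.

The real Jordan decomposition gives commuting matrices with $A=A_eA_+$, where $A_+$ has positive eigenvalues and $A_e$ generates a group with compact closure $\mathsf K$. Let $\mathsf K_0$ be the identity component of $\mathsf K$ and $m$ its index. In Sections~\ref{sec:pre} and~\ref{sec:stat} we use a $\mathsf K$-invariant inner product for which $\|A\|<1$. The constants $c,C>0$ may change from line to line.

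\subsection{Entropy at a scale}

Let $G_n$, $n\in\Z$, be independent standard Gaussian vectors, independent of all other variables, and put $W_t=\sum_{n\ge t}A^nG_n$. For a subspace $E$, let $\pi$ be the orthogonal projection onto $E^\perp$ and put $|v|_t=\dist(A^{-t}v,A^{-t}E)$. For a bounded random vector $Y$ and integers $t<u$, define
\[
 Y_t=\pi(Y+W_t),\qquad H_t(Y)=H_t^E(Y)=I(Y;Y_t),
\]
\[
 H_{t,u}(Y)=H_u(Y)-H_t(Y)=I(Y;Y_u\,|\,Y_t).
\]
Here $I$ is mutual information. We write $H_t(Y|\cF)$ for the mean of $H_t$ over the conditional laws given $\cF$. The following hold with constants depending only on $A$.
\begin{enumerate}
\item[(H1)] $H_t$ is translation invariant, and $H_{t+1}^{AE}(AY)=H_t^E(Y)$.
\item[(H2)] $H_t(Y)-H_t(Y|\cF)=I(\cF;Y_t)$ and $H_{t,u}(Y)-H_{t,u}(Y|\cF)=I(\cF;Y_u|Y_t)$. In particular, conditioning decreases both quantities.
\item[(H3)] If $|Y-Y'|_t\le\eps$, then $|H_t(Y)-H_t(Y')|\le C\eps$.
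\item[(H4)] $H_{t,t+1}\le C$. For each $\ell$, if the laws of $Y_0$ and $Y_0'$ are close enough in total variation, then $|H_{-\ell,0}(Y)-H_{-\ell,0}(Y')|\le C$.
\end{enumerate}
Property (H2) is the chain rule. For (H3), interpolate linearly and use that Gaussian smoothing bounds the Fisher information. For (H4), note that $H_t$ is within $C$ of the Shannon entropy for a partition of $\R^d/E$ into unit cubes of $|\cdot|_t$.

\subsection{Sums of algebraic numbers}

We use the following consequence of the Subspace Theorem. Absolute values are normalised so that the product formula holds.

\begin{theorem}[Evertse {\cite[Theorem 2]{Eve}}]\label{thm:evertse}
Let $S$ be a finite set of places of a number field, containing the archimedean ones. Let $v\in S$, $k\ge1$ and $\eps>0$. There is $c>0$ such that all algebraic integers $x_1,\ldots,x_k$ of the field with no vanishing non-empty subsum satisfy
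\[
 |x_1+\cdots+x_k|_v\prod_{i=1}^k\prod_{w\in S}|x_i|_w\ge c\,\|\mathbf x\|^{-\eps}\max_i|x_i|_v,
\]
where $\|\mathbf x\|$ is the largest modulus of a complex conjugate of any $x_i$.
\end{theorem}

\section{Stationary digit processes}\label{sec:stat}

\subsection{Equivariant subspaces}\label{sec:equi}

Let $(T_n)_{n\in\Z}$ be an ergodic stationary process with finitely many values in $\R^d$. Denote its shift by $\sigma$ and its entropy by $h$, and define $S_n$ as before. Let $\cP_n$ be generated by $(T_i)_{i<n}$, and write $\cP=\cP_0$.

An \emph{equivariant subspace} is a $\cP$-measurable random subspace $E$ with $E=A(E\circ\sigma)$. It is then $\cP_n$-measurable for every $n$. By (H1) and (H2), the numbers
\[
 a_t=H^E_{t,t+1}\Bigl(\sum_{n\ge0}A^nT_n\,\Big|\,\cP\Bigr)
\]
are non-decreasing in $t$. Using (H3), define
\[
 e(E)=\lim_{t\to\infty}a_t=\lim_{n\to\infty}\tfrac1nH_n^E(S_n|\cP),\qquad
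 g(E)=\liminf_{n\to\infty}\tfrac1nH(S_n\bmod E\,|\,\cP).
\]

Every forward $A_+$-orbit in a Grassmannian converges to a fixed point of $A_+$. So every $A$-orbit approaches the set of these fixed points, and recurrence gives $A_+E=E$ almost surely. By ergodicity, $E$ has the Haar distribution on a $\mathsf K$-orbit. The Jacobian of $A$ on $E$ is therefore a constant, which we denote by $e^{-\chi(E)}$.

The orbit $\cO=\mathsf K_0E$ takes at most $m$ values. The \emph{core} of $E$ is $V=\bigcap_{E_1\in\cO}E_1$. It is equivariant, $A^mV=V$, and $\chi(V)\le\chi(E)$. The functions $k\mapsto\dist(v,kE_1)^2$ on $\mathsf K_0$ are trigonometric polynomials of bounded degree. By the Remez inequality, for every $v\notin V$,
\begin{equation}\label{eq:remez}
 \PP\Bigl(\dist(v,E)\le\eps\max_{E_1\in\cO}\dist(v,E_1)\,\Big|\,\cO\Bigr)\le C\eps^c.
\end{equation}
In particular $v\notin E$ almost surely, and hence $g(E)=g(V)$.

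\begin{theorem}\label{thm:entropy}
There is an equivariant subspace $V$ with $A^mV=V$ and $e(0)\ge\chi(V)+g(V)$.
\end{theorem}

\subsection{Periods}

Fix an equivariant subspace $E$. Put $Y^L=\sum_{n\ge-L}A^nT_n$, let $f_L$ be the density of $\pi(Y^L+W_0)$ given $\cP_{-L}$, and set
\[
 D_L(w)=\|f_L-f_L(\cdot+\pi w)\|_1,\qquad w\in\R^d.
\]
These functions are uniformly Lipschitz, and convexity gives $D_{L+1}(w)\le\EE(D_L(w)|\cP_{-L-1})$. By reverse submartingale convergence, $D_L$ converges almost surely, uniformly on compact sets, to a subadditive even function $D$. Its zero set $\Gamma$ is a closed subgroup containing $E$. Let $E'$ be the identity component of $\Gamma$.

\begin{lemma}\label{lem:periods}
The subspace $E'$ is equivariant, $\Gamma=E'$, and
\[
 e(E)+\chi(E)\ge e(E')+\chi(E').
\]
\end{lemma}

\begin{proof}
Adding noise decreases total variation distances, so $D(Aw)\le(D\circ\sigma)(w)$. Thus $A(\Gamma\circ\sigma)\subset\Gamma$. By stationarity $\dim E'$ is constant along orbits, and so $E'$ is equivariant. The number $s=\dist(\Gamma\setminus E',E')\in(0,\infty]$ satisfies $s\le\|A\|\,s\circ\sigma$. Stationarity forces $s=\infty$, that is, $\Gamma=E'$.

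Fix $\ell$. Given $E'$, let $\Theta$ be independent of the process and uniform on the unit ball of $A^\ell E'$. Then $A^{-\ell}\Theta\in E'$. As $L\to\infty$, adding this vector to $Y^L$ changes $f_L$ by a vanishing amount in $L^1$. For large $L$, properties (H4), (H2) and (H3) give
\[
 \ell e(E)\ge H_{-\ell,0}(Y^L|\cP_{-L})\ge H^E_0(Y^\ell+A^{-\ell}\Theta\,|\,\cP_{-\ell})-C.
\]
By the chain rule and data processing, the last entropy is at least
\[
 H_0^{E'}(Y^\ell|\cP_{-\ell})+H_0^E(A^{-\ell}\Theta|\cP_{-\ell}).
\]
The first term is $\ell e(E')+o(\ell)$. The second is at least $\ell(\chi(E')-\chi(E))-C$, because the image of $A^{-\ell}\Theta$ in $E'/E$ has density at most $Ce^{-\ell(\chi(E')-\chi(E))}$. Let $\ell\to\infty$.
\end{proof}

\subsection{Hidden entropy}

The next lemma says that, if $g(E)>e(E)$, then arbitrarily old digits still carry entropy at the present scale.

\begin{lemma}\label{lem:hidden}
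Suppose that $g(E)>e(E)$. There is $c>0$ such that, for all $K>L\ge1$, some $L_0>K$ satisfies $H_{0,1}(U|\cF)\ge c$, where
\[
 U=\sum_{-L_0\le n<-L}A^nT_n
\]
and $\cF$ is generated by $\cP_{-L_0}$ and $(T_n)_{-K\le n<-L}$.
\end{lemma}

\begin{proof}
Let $r>K$ tend to infinity through multiples of $m$. Constants will not depend on $r$, $K$ or $L$. The objects below depend on $\cO$, on which we condition throughout.

\emph{Bands.} Let $\|v\|_t$ be the maximum of $\dist(A^{-t}v,A^{-t}E_1)$ over $E_1\in\cO$. Then $|v|_t\le\|v\|_t$. When $t$ increases by one, both seminorms grow by a factor between $\|A\|^{-1}$ and $\|A^{-1}\|$. The \emph{depth} $\tau(v)$ is the least $t$ with $\|v\|_t\ge1$. It is infinite exactly on the core $V$.

Consider the differences of possible values of $S_r$. They are combinations of finitely many fixed vectors, namely $A^it$ with $i<\deg P$ and $t$ a digit, with rational coefficients of height at most $e^{Cr}$. Hence there is a fixed $b_0$ such that any $b_0$ differences satisfy a non-trivial integer relation with coefficients at most $e^{Cr}$. If their depths are finite, the two smallest depths occurring in the relation differ by at most $Cr$. So the finite depths lie in at most $C$ intervals of length $Cr$.

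By \eqref{eq:remez} and a union bound, there is $C_1$ such that, with probability $1-o(1)$,
\begin{equation}\label{eq:resolve}
 |v|_{\tau(v)+C_1r}\ge e^r\quad\text{for every difference $v$ of finite depth.}
\end{equation}
Cover $[0,2r]$ and the $C_1r$-neighbourhood of the finite depths by disjoint intervals $I_1<\cdots<I_b$ with endpoints in $r\Z$, where $b\le C$, $|I_j|\le Cr$ and $I_1\supset[0,2r]$. Write $\max I_j=l_jr$.

\emph{Labels.} For $1\le j\le b$, identify two values of $S_r$ if their difference has depth greater than $l_jr$. For large $r$ this is an equivalence relation. Let $Q^j$ be the class of $S_r$, so that $Q^b=S_r\bmod V$. Let $Q^0$ be trivial, $Q^{b+1}=(T_0,\ldots,T_{r-1})$, and $l_{b+1}=l_b+1$.

For $j\ge1$, call $Q_i^j=Q^j\circ\sigma^{ir}$ a \emph{label} of block $i$, with \emph{date} $i+l_j$. Order the labels by date, breaking ties by $j$, and put $c_j=H(Q^j|Q^{j-1})$. The labels grouped by date form a generator for $\sigma^r$. Therefore
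\[
 \sum_{j=1}^{b+1}H(Q^j\,|\,\text{earlier labels})=rh,\qquad \sum_{j=1}^{b+1}c_j=rh+o(r).
\]
Each term of the first sum is at most $c_j$, and so it is at least $c_j-o(r)$.

Fix $C_2\ge2+\max_j|I_j|/r$. For $j\le b$, let $\cG_j$ be generated by the labels earlier than $Q_0^j$ and by the following labels of blocks $i\ne0$: all those of date at most $l_j+C_2$, and all those with $l_j-C_2\le i\le l_j$. There are boundedly many additional labels, and $\cG_j$ contains $Q_i^{j'-1}$ whenever it contains $Q_i^{j'}$. Apply the chain rule to the additional labels, once with $Q_0^j$ and once without it. This gives
\[
 H(Q^j|\cG_j)\ge c_j-o(r).
\]

\emph{Choice of scale.} By \eqref{eq:resolve}, $H_{l_jr}(S_r|\cG_j)\ge c_j-o(r)$. For $j\ge2$ we have $H_{\min I_j}(S_r|\cG_j)\le C$, because $Q^{j-1}$ is known. For $j=1$, property (H2) and $I(Q^{b+1};\cP)=o(r)$ give $H_{r+K}(S_r|\cG_1)\le e(E)r+o(r)$. Moreover, $\sum_{j\le b}c_j\ge g(E)r-o(r)$. The bands contain at most $Cr$ scales in total. So for some value of $\cO$ there are $j$ and $t\in I_j$, with $t\ge r+K$, such that
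\[
 H_{t,t+1}(S_r|\cG_j)\ge c.
\]

Choose $n_0\in r\Z$ with $n_0<0$ and $\cP_{n_0}\subset\cG_j$. The digits $(T_n)_{t-K\le n<t-L}$ are $\cG_j$-measurable. Suppose that $Q_i^{j'}$ is the first label of a block $i\ne0$ missing from $\cG_j$. Then the contribution of this block is known up to a vector of depth at least $ir+\min I_{j'}\ge t+r$, or up to $V$ if $j'=b+1$. For fixed $j'$ these bounds increase by $r$ with $i$, so the errors have total $|\cdot|_{t+1}$-size $o(1)$. Thus $\sum_{n_0\le n<t-L}A^nT_n$ is the sum of $S_r$, a $\cG_j$-measurable vector, and an error $o(1)$. Apply (H3), remove conditioning by (H2), and shift time by $t$. Removing the conditioning on $\cO$ costs at most a factor $m$.
\end{proof}

\begin{lemma}\label{lem:terminal}
If $E'=E$, then $e(E)\ge g(E)$.
\end{lemma}

\begin{proof}
Suppose not, and let $\eps>0$. Choose $s$ with $\|A\|^s<\eps$, and then any $L$ so large that $s(e(E)-a_{L-s})<\eps$. By martingale convergence we can choose $K$ so that $\bar f=\EE(f_L|\cF)$ satisfies $\EE\|f_L-\bar f\|_1<\eps$, whatever $L_0$ is. Let $U$ and $\cF$ be given by Lemma~\ref{lem:hidden}.

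Observe $U$ at scale $0$ using an independent copy of the noise. Let $U'$ be a new sample from the law of $U$ given $\cF$ and this observation, and put $w=\pi(U-U')$. Since $w$ is a difference of two Gaussian vectors, $\EE|w|^4\le C$. Given $U$ and its observation at scale $0$, its observation at scale $1$ is Gaussian, with mean affine in $\pi U$ and covariance bounded below. Convexity of relative entropy therefore gives $H_{0,1}(U|\cF)\le C\EE|w|^2$. Hence
\begin{equation}\label{eq:flip}
 \PP(c\le|w|\le1/c)\ge c
\end{equation}
for some $c>0$ independent of $\eps$ and $L$.

Let $\cU=\{U,U'\}$ be the unordered pair. Given $\cF$ and $\cU$, the vector $U$ is uniform on $\cU$. Put $Y=U+Y^L$. Let $d_t$ be the total variation distance between the two conditional laws of $Y_t$ that correspond to the two values of $U$, with $d_t=0$ if $U=U'$.

Given $\cF$, $U$ and $U'$, the density of $Y_0$ is $\bar f(\cdot-\pi U)$ up to an $L^1$ error of mean at most $\eps$. Consequently $\EE D_L(w)\le2\EE d_0+4\eps$. The additional noise in $Y_{-s}$ has covariance at least $\eps^{-2}$, and so $\EE d_{-s}\le C\eps$.

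The variables $U$ and $\cU$ and the algebra $\cF$ are generated by $\cP_{-L}$ and independent randomness. By the chain rule and (H2),
\[
 I(U;Y_0\,|\,Y_{-s},\cF,\cU)\le I(\cP_{-L};Y_0\,|\,Y_{-s},\cP_{-L_0})=\sum_{i=1}^s(a_{L_0-i}-a_{L-i})<\eps.
\]
The information that a sample gives about a fair choice between two laws at distance $d_t$ lies between $d_t^2/2$ and $d_t$. Thus $\EE d_0^2/2\le\EE d_{-s}+\eps$, and $\EE D_L(w)\le C\sqrt\eps$.

Since $\Gamma=E$, the minimum of $D$ on $\{w\in E^\perp:c\le|w|\le1/c\}$ is almost surely positive. For small $\eps$ and large $L$ this contradicts \eqref{eq:flip}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Start from the zero subspace and repeat $E\mapsto E'$ until $E'=E$. Lemmas~\ref{lem:periods} and~\ref{lem:terminal} give $e(0)\ge\chi(E)+g(E)$. Let $V$ be the core of $E$.
\end{proof}

\subsection{Near collisions}

\begin{proposition}\label{prop:collision}
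Let the digits be independent with a finitely supported law $q$. Suppose that $\PP(S_n\in x+V)\le\Delta_n(V)$ for all $x$ and all $V\subsetneq\R^d$ with $A^nV=V$. Then, for each $R>0$,
\[
 \PP(|A^{-n}S_n|\le R)\le e^{-\chi n+o(n)}.
\]
\end{proposition}

\begin{proof}
Suppose that the probability is at least $e^{-\kappa n}$ for infinitely many $n$, where $\kappa<\chi$. Condition on this event and put $Z_t=-A^{-t}S_t$. Since $Z_t=T_t+AZ_{t+1}$, the vectors $Z_0,\ldots,Z_n$ are uniformly bounded. Under the conditioned law,
\[
 -\kappa n\le H(T_0,\ldots,T_{n-1})+\sum_{t<n}\EE\log q(T_t)\le\sum_{t<n}\bigl(H(T_t|Z_t)+\EE\log q(T_t)\bigr).
\]
Average the laws of $(T_t,Z_t)$ over $t$ and take a weak limit. Conditional entropy of a finite variable is concave and upper semicontinuous. We obtain a pair $(T,Z)$ such that $H(T|Z)+\EE\log q(T)\ge-\kappa$ and $A^{-1}(Z-T)$ has the law of $Z$.

This pair defines a two-sided stationary Markov chain with $Z_0=\sum_{n\ge0}A^nT_n$. Invariant events of the digit process are $\cP$-measurable. So some ergodic component satisfies
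\[
 H(T_0|\cP,Z_0)+\EE\log q(T_0)\ge-\kappa.
\]
For this component put $\delta=-h-\EE\log q(T_0)\ge0$. The chain rule and (H3) give
\[
 nH(T_0|\cP,Z_0)=H(T_0,\ldots,T_{n-1}|\cP,Z_0)\le nh-H_n^0(S_n|\cP)+C.
\]
Hence $e(0)\le\kappa-\delta$.

Let $V$ be given by Theorem~\ref{thm:entropy}. It is proper, as $\chi(V)\le e(0)<\chi$. For $n$ divisible by $m$, apply Gibbs' inequality to the digit words in each coset of $V$. This yields
\[
 nh-H(S_n\bmod V\,|\,\cP)+n\EE\log q(T_0)\le-n(\chi-\chi(V)).
\]
Therefore $e(0)\ge\chi(V)+g(V)\ge\chi-\delta$, a contradiction.
\end{proof}

\section{Square-integrable densities}\label{sec:four}

\subsection{Coding the frequencies}

Assume the hypotheses of Theorem~\ref{thm:B}, with $\varrho<1$, and return to the standard inner product. After a translation, the digits are $t_0=0,t_1,\ldots,t_k$, with positive weights $p_0,\ldots,p_k$. For any $d$ consecutive integers $n$, the vectors $A^nt_i$ span $\R^d$, since otherwise their span would give $\varrho>1$.

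Put $B=A^\top$ and define
\[
 y_n(\xi)=(\langle\xi,A^{-n}t_i\rangle)_{i=1}^k,\qquad
 \phi(y)=\Bigl|p_0+\sum_{j=1}^kp_je^{2\pi\mathrm i\,y^{(j)}}\Bigr|^2.
\]
Then $y_n(B^s\xi)=y_{n-s}(\xi)$, and
\[
 |\widehat\nu(B\xi)|^2=e^{-\Psi(\xi)},\qquad\text{where }\Psi(\xi)=-\sum_{n<0}\log\phi(y_n(\xi)).
\]
Let $\|y\|$ be the sup-norm distance from $y$ to $\Z^k$. We have $-\log\phi(y)\ge c\|y\|^2$.

Fix $\alpha\in(0,1)$ with $(1+\alpha/\sum p_i^2)\varrho\le1$, and put
\[
 \psi=-\log(\alpha+(1-\alpha)\phi)\le-(1-\alpha)\log\phi.
\]
The function $\psi$ is smooth, even and periodic, and vanishes at $0$. It corresponds to the digit law $q=\alpha\delta_0+(1-\alpha)q_0$, where $q_0$ is the law of the difference of two independent digits. We have $q\le(1+\alpha/\sum p_i^2)q_0$. By the Cauchy--Schwarz inequality, $\PP(S_n-S_n'\in x+V)$ is largest at $x=0$. So Proposition~\ref{prop:collision} applies to $q$.

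For a parameter $\theta\in[1/3,2/3]$, the \emph{code} of $\xi$ consists of the integer vectors
\[
 \mathsf k_n(\xi)=\lfloor y_n(\xi)+\theta\rfloor,
\]
computed coordinatewise. They vanish for all sufficiently negative $n$. The \emph{prefix} at time $n$ is $(\mathsf k_i)_{i<n}$. Its last $d$ entries determine $B^{-n}\xi$ up to a bounded error, so each prefix allows at most $C$ values of $\mathsf k_n$. All constants below are uniform in $\theta$.

\begin{lemma}\label{lem:window}
There is $\omega(\ell)=o(\ell)$ such that, for every bounded random vector $\xi$ and every interval $I=[a,a+\ell)$,
\[
 H\bigl((\mathsf k_n)_{n\in I}\,\big|\,\mathsf k_{a-d},\ldots,\mathsf k_{a-1}\bigr)\le\sum_{n\in I}\EE\psi(y_n(\xi))+\omega(\ell).
\]
\end{lemma}

\begin{proof}
We may take $a=0$. The conditioning confines $\xi$ to a ball of bounded radius. Partition $\R^d$ into the images of unit cubes under $B^\ell$. On each cell, $F=\sum_{0\le n<\ell}\psi\circ y_n$ varies by at most $C$. Each cell is cut by at most $C\ell$ of the hyperplanes defining the code, so it contains at most $C\ell^d$ different words $(\mathsf k_n)_{n\in I}$. By Gibbs' inequality, the entropy minus $\EE F$ is at most
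\[
 \log\Bigl(C\ell^de^{\chi\ell}\sup_{z}\int_{|\xi-z|\le C}e^{-F(\xi)}\,\mathrm d\xi\Bigr).
\]
The non-negative function $e^{-F}$ is the Fourier transform of the law of $A^{1-\ell}S_\ell$ for the digit law $q$. Majorise the indicator of the ball by an integrable function with compactly supported Fourier transform. The integral is then at most $C\PP(|A^{-\ell}S_\ell|\le C)$, and Proposition~\ref{prop:collision} applies.
\end{proof}

\subsection{The arithmetic input}

Fix $0<\eta<1/10$ such that $2\eta$ times the sum of the absolute values of the coefficients of $P$ is less than one.

\begin{lemma}\label{lem:arith}
For each $c_0>0$ there is an integer $\Lambda\ge2$ with the following property. For every large $M$, every sufficiently large integer $T$ depending on $M$, and every $z$ with $c_0\le|z|\le1/c_0$, the set
\[
 \{n\in[T,\Lambda T):\|y_n(z)\|\ge2\eta\}
\]
cannot be covered by $M$ intervals of length $T/M^3$.
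\end{lemma}

\begin{proof}
\emph{Linear conditions.} The product $Q_z(x)=P(x)\sum_{n\ge0}y_n(z)x^n$ is a vector of polynomials of degree less than $\deg P$, depending linearly on $z$. Let $m_n\in\Z^k$ be nearest to $y_n(z)$, and put
\[
 F(x)=\sum_{n\ge0}b_nx^n=P(x)\sum_{n\ge0}m_nx^n=Q_z(x)-P(x)\sum_{n\ge0}(y_n(z)-m_n)x^n.
\]
The vectors $b_n$ are integral and uniformly bounded. Moreover, $b_n=0$ if $n\ge\deg P$ and $\|y_i(z)\|<2\eta$ for $n-\deg P\le i\le n$.

By the \emph{jet} at a root $\lambda$ of $P$ of multiplicity $\mu$ we mean the Taylor expansion modulo $(x-\lambda)^\mu$. The jets of $Q_z$ at the eigenvalues of $A$ determine $z\in\C^d$. The jet at $\lambda$ depends only on the component of $z$ in the corresponding generalised eigenspace of $B$. The series $F$ has two properties:
\begin{enumerate}
\item[(a)] its jet vanishes at each root of $P$ of absolute value less than one that is $p$-adic, or complex and not an eigenvalue of $A$;
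\item[(b)] at each eigenvalue, its jet is that of $Q_{z'}$ for some $z'\in\C^d$.
\end{enumerate}
Call $G\in\Z[x]^k$ \emph{exact} if it satisfies (a) and (b) in case (i), or satisfies (a) in case (ii).

\emph{An exact polynomial has zero jets at the eigenvalues.} In case (ii) this follows by Galois conjugation. In case (i), a single $z'$ gives all the jets of $G$, and $z'$ is real by uniqueness. Suppose that $z'\ne0$, and write $G/P=\sum m_n'x^n$.

By (a), the reciprocals of the poles of $G/P$ are algebraic integers. Hence the $k$ rational coordinate sequences of $(m_n')$ and their shifts generate a lattice in a finite-dimensional real space of sequences. By (a) and (b), $m_n'-y_n(z')$ grows at most polynomially. So the expanding subspace for the shift consists of the sequences $(\langle z',A^{-n}u\rangle)_{n\ge0}$ with $u\in\R^d$. It is isomorphic to $\R^d/V$ for a proper $A$-invariant subspace $V$.

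To a digit word of length $n$, associate the sum over $i<n$ of the $i$th shift of the coordinate sequence of its $i$th digit, where $t_0$ gives the zero sequence. These lattice points lie in a convex body which contains the unit ball and has volume at most $Cn^C/\Delta_n(V)$. They determine $\sum_{i<n}A^{-i}T_i$ modulo $V$. Thus $S_n$ takes at most $Cn^C/\Delta_n(V)$ values modulo $V$. This gives $\varrho\ge1$, a contradiction.

\emph{Construction of an exact polynomial.} Suppose that the cover exists. Then the support of $(b_n)$ in $[0,\Lambda T)$ lies in disjoint intervals $I_0<I_1<\cdots<I_{M'}$ with $M'\le M$, where $[0,T)\subset I_0\subset[0,2T)$ and $\sum_{i\ge1}|I_i|\le2T/M^2$. Put $n_i=\min I_i$.

Exactness is expressed by finitely many equations $\sum_n\beta(n,b_n)\lambda^n=0$, all satisfied by $F$. In each, $\beta$ is a polynomial with algebraic coefficients, linear in $b_n$, and the series converges at a place $v$ of a number field with $|\lambda|_v<1$. Fix one equation, and let $x_i$ be the sum over $n\in I_i$. Below, $C$ is independent of $\Lambda$ and $M$, and $o(T)$ is for fixed $\Lambda$ and $M$.

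We have $|x_i|_v\le|\lambda|_v^{n_i}e^{o(T)}$, and $\lambda^{-n_i}x_i$ has height at most $e^{C|I_i|+o(T)}$. Clear denominators using a power of a fixed rational integer. Apply Theorem~\ref{thm:evertse}, choosing $S$ so that $\lambda$ and this integer are $S$-units. For every non-empty index set $J$ with no vanishing subsum, we get
\begin{equation}\label{eq:subsum}
 \Bigl|\sum_{i\in J}x_i\Bigr|_v\ge|\lambda|_v^{\min_{i\in J}n_i}\exp\Bigl(-C\sum_{i\in J}|I_i|-o(T)\Bigr).
\end{equation}

Partition the indices into minimal vanishing subsums and a remainder with no vanishing subsum. The sum of all the $x_i$ has absolute value at most $|\lambda|_v^{\Lambda T}e^{o(T)}$. By \eqref{eq:subsum}, every index in the remainder has $n_i\ge(\Lambda-C)T$. Next apply \eqref{eq:subsum} to a minimal vanishing subsum with its last term removed. Its numbers $n_i$ lie within $CT$ of each other if it contains the index $0$, and within $CT/M^2$ of each other if it does not.

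Take $\Lambda\ge2C+4$. The interval $[(C+2)T,(C+3)T]$ contains a gap of length at least $T/(3M)$ that meets no $I_i$. For large $M$, no minimal vanishing subsum straddles this gap, and the remainder lies to its right. The gap does not depend on the equation. Hence the truncation $G$ of $F$ at the gap is exact.

The jets of $G$ at the eigenvalues differ from those of $Q_z$ by $O(e^{-cT})$. As $|z|\ge c_0$, they are not all zero for large $T$. This is a contradiction.
\end{proof}

\subsection{Branching before a quiet stretch}

Call $n<0$ \emph{loud} for $\xi$ if $\|y_n(\xi)\|\ge\eta$, and let $\cL(\xi)$ be the finite set of loud times. For $n<0$, let $R_n=R_n(\xi)$ be the largest $R\le|n|$ such that some $\xi'\in\R^d$ with the same prefix at time $n$ has no loud time in $[n,n+R)$. Fix one such $\xi'$ for each prefix, and call it the \emph{default}.

Given a threshold $R_*$, call $n$ \emph{active} if $R_n<R_*$, and \emph{inactive} otherwise. This depends only on the prefix. For a random $\xi$, split the entropy $H(\mathsf k_n|\text{prefix})$ as $h_n+h_n'$, the contributions of active and inactive prefixes respectively.

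\begin{lemma}\label{lem:quiet}
For each $\eps>0$ there is $R_*$ such that every bounded random vector $\xi$ satisfies
\[
 \sum_{n<0}h_n'\le\eps\bigl(\EE\#\cL(\xi)+1\bigr).
\]
\end{lemma}

\begin{proof}
Call an inactive time $n$ a \emph{deviation} if $\mathsf k_n(\xi)\ne\mathsf k_n(\xi')$, where $\xi'$ is the default. Compare the conditional law of $\mathsf k_n$ with the law that gives mass $1-R_n^{-2}$ to the default value and shares the rest equally. Gibbs' inequality gives, for large $R_*$,
\[
 \sum_nh_n'\le2\,\EE\sum_{n\text{ inactive}}R_n^{-2}+3\,\EE\sum_{n\text{ a deviation}}\log R_n.
\]
Since $R_n$ is at least the distance from $n$ to the next point of $\cL(\xi)\cup\{0\}$, the first sum is at most $C(\#\cL(\xi)+1)/R_*$. We show that, for large $M$ and $R_*$ large in terms of $M$, the second sum is at most $C\#\cL(\xi)/M$.

At a deviation $n$, the vectors $y_n(\xi)$ and $y_n(\xi')$ differ by at least $1/3-\eta$, while the prefixes agree. Hence $z=B^{-n}(\xi-\xi')$ satisfies $c_0\le|z|\le1/c_0$ for a fixed $c_0$. Let $T$ be any power of $\Lambda$ in $[R_n^{1/4},R_n^{1/2}]$; there are at least $c\log R_n$ of them. By Lemma~\ref{lem:arith}, the set $\cL(\xi)\cap[n+T,n+\Lambda T)$ cannot be covered by $M$ intervals of length $T/M^3$.

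For $x\in\cL(\xi)$, let $\ell(x)\le\infty$ be the supremum of the lengths of the dyadic intervals in which $x$ is the first loud time. The interval $[n+T,n+\Lambda T)$ contains at least $M$ loud times with $\ell(x)>T/(2M^3)$, and at most two with $\ell(x)\ge\Lambda T$. Let $n$ \emph{charge} the loud times in this interval for which
\begin{equation}\label{eq:charge}
 T/(2M^3)<\ell(x)<\Lambda T.
\end{equation}
The intervals for different $T$ are disjoint, so $n$ charges at least $cM\log R_n$ points.

It remains to see that no point is charged twice. Suppose that deviations $n_1<n_2$ charge $x$, with parameters $T_1$ and $T_2$. Then $n_2<n_1+\Lambda T_1$. The defaults at $n_1$ and $n_2$ have the same code before $n_1$ and different codes at $n_1$. Apply Lemma~\ref{lem:arith} to their difference, with $T=\Lambda T_1$. The first default has no loud time in $[n_1+\Lambda T_1,n_1+\Lambda^2T_1)$, so the second has one. Thus $R_{n_2}\le\Lambda^2T_1$ and $T_2\le\Lambda\sqrt{T_1}$. But \eqref{eq:charge} gives $T_2>T_1/(2\Lambda M^3)$. Since $T_1\ge R_*^{1/4}$, these inequalities are incompatible for large $R_*$.
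\end{proof}

\subsection{Active branching}

Let $\xi$ be bounded, with a law invariant under $\xi\mapsto-\xi$. For $n<0$ put
\[
 u_n=\EE\|y_n(\xi)\|^2,\qquad c_n=\EE\psi(y_n(\xi)).
\]
Let $b_n$ now denote the probability that $[n,n+R_*)$ meets $\cL(\xi)\cup\{0\}$. It does not depend on $\theta$, and it bounds the probability that $n$ is active. Let $\bar h_n$ be the average of $h_n$ over $\theta\in[1/3,2/3]$.

\begin{lemma}\label{lem:sums}
Let $x_1,\ldots,x_J$ be independent, identically distributed, symmetric vectors in $\R^k$ with $\sum_j\EE\|x_j\|^2\le\delta\le1$. Then
\[
 \EE\psi\Bigl(\sum_jx_j\Bigr)\le\sum_j\EE\psi(x_j)+C\delta^2,
\]
and the entropy of the \emph{carry} $\lfloor\sum_jx_j+\theta\rfloor-\sum_j\lfloor x_j+\theta\rfloor$, averaged over $\theta$, is at most $C\delta^{5/4}$.
\end{lemma}

\begin{proof}
By symmetry, a sum $w$ of $i$ of the vectors satisfies $\EE\|w\|^2\le Ci\delta/J$. The smooth periodic function
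\[
 \tfrac12(\psi(w+x)+\psi(w-x))-\psi(w)-\psi(x)
\]
is even in each variable and vanishes when either variable is zero. It is therefore at most $C\|w\|^2\|x\|^2$. Adding the vectors one at a time proves the first claim.

For the second claim, consider one coordinate. The carry of two numbers $w$ and $x$ has absolute value at most one. It vanishes if $\|w\|,\|x\|<1/6$, and it is non-zero for at most a proportion $3\min\{\|w\|,\|x\|\}$ of the values of $\theta$. So its absolute value, averaged over $\theta$, is at most $C(\|w\|^2\|x\|+\|w\|\|x\|^2)$. Split the sum repeatedly into two halves. The total carry has mean absolute value at most
\[
 C\sum_{i\ge0}2^i(2^{-i}\delta)^{3/2}\le C\delta^{3/2}.
\]
An integer variable of mean absolute value $\mu$ has entropy at most $C\mu^{5/6}$, and the claim follows by concavity.
\end{proof}

\begin{lemma}\label{lem:active}
For each $\eps>0$ there is $C_\eps$, independent of the law of $\xi$, such that
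\[
 \sum_{n<0}\bar h_n\le\sum_{n<0}c_n+3\eps\sum_{n<0}(u_n+b_n)+C_\eps.
\]
\end{lemma}

\begin{proof}
Choose $\delta>0$ small in terms of $\eps$, and then $\ell\ge d$ with $\omega(\ell)\le\eps\delta\ell/2$. For $a\le-\ell$ put $I=[a,a+\ell)$ and $m_a=\sum_{a-2\ell\le n<a+\ell}(u_n+b_n)$. We claim that
\begin{equation}\label{eq:local}
 \frac1\ell\sum_{s=0}^{\ell-1}\sum_{n\in I}(\bar h_{n-s}-c_{n-s})\le\eps m_a.
\end{equation}
This is clear if $m_a=0$. If $m_a\ge\delta\ell$, it follows from Lemma~\ref{lem:window} applied to each $I-s$.

Otherwise put $J=\lceil\delta\ell/m_a\rceil$, so that $\delta\le Jm_a/\ell\le2\delta$. Take independent copies $\xi_1,\ldots,\xi_J$ of $\xi$ and independent shifts $s_j$, uniform on $\{0,\ldots,\ell-1\}$. Set
\[
 \zeta_j=B^{s_j}\xi_j,\qquad\zeta=\sum_j\zeta_j,\qquad\mathsf k_n^*=\sum_j\mathsf k_n(\zeta_j).
\]
For each $n\in[a-d,a+\ell)$ we have $\sum_j\EE\|y_n(\zeta_j)\|^2\le2\delta$. The expected number of $j$ for which $n-s_j$ is active for $\xi_j$ is also at most $2\delta$.

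Let $\cG_n$ be generated by the shifts and by the prefixes of all the $\zeta_j$ at time $n$. Given $\cG_n$, the summands of $\mathsf k_n^*$ are independent. So its entropy is at least the largest entropy of an active summand. This maximum is at least the sum of the active entropies minus $C$ times the number of active pairs. By the chain rule,
\[
 H\bigl((\mathsf k_n^*)_{n\in I}\,|\,\cG_a\bigr)\ge\frac J\ell\sum_s\sum_{n\in I}h_{n-s}-C\delta^2\ell.
\]

For an upper bound, reveal the carries $\mathsf k_n(\zeta)-\mathsf k_n^*$ for $n\in[a-d,a+\ell)$. Together with $\cG_a$, they determine $\mathsf k_{a-d}(\zeta),\ldots,\mathsf k_{a-1}(\zeta)$. Apply Lemma~\ref{lem:window} to $\zeta$, and then Lemma~\ref{lem:sums}. The average of the same entropy over $\theta$ is at most
\[
 \frac J\ell\sum_s\sum_{n\in I}c_{n-s}+C\delta^{5/4}\ell+\omega(\ell).
\]
Compare the two bounds and divide by $J\ge\delta\ell/m_a$. This proves \eqref{eq:local}, provided that $C\delta^{1/4}\le\eps/2$.

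Finally, sum \eqref{eq:local} over $a\le-\ell$ and divide by $\ell$. The term $\bar h_n-c_n$ receives weight one for $n\le-2\ell$, and a weight in $[0,1]$ otherwise. Since $\bar h_n\le C$ and $c_n\ge0$, the lemma follows with $C_\eps=C\ell$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:sets}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $\varrho<1$. Let $Z$ be the integral of $e^{-\Psi}$ over a ball centred at the origin, and let $\xi$ have density $e^{-\Psi}/Z$ on this ball. Its law is symmetric, and $\kappa=\EE\Psi(\xi)$ is finite.

The differential entropy of $\xi$ is $\log Z+\kappa$. The code $(\mathsf k_n)_{n<0}$ determines $\xi$ up to a bounded error. Hence, for every $\theta$,
\[
 \log Z+\kappa\le\sum_{n<0}(h_n+h_n')+C.
\]
We also have
\[
 \sum_nc_n\le(1-\alpha)\kappa,\qquad \sum_nu_n+\EE\#\cL(\xi)\le C\kappa,\qquad \sum_nb_n\le CR_*(\kappa+1).
\]
By Lemma~\ref{lem:quiet}, choose $R_*$ so that $\sum h_n'\le\alpha\kappa/3+1$. Then Lemma~\ref{lem:active}, with $\eps$ small in terms of $R_*$, gives $\sum\bar h_n\le(1-2\alpha/3)\kappa+C$. Neither choice depends on the ball. Averaging over $\theta$, we obtain
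\[
 \log Z\le C-\alpha\kappa/3\le C.
\]
Thus $\widehat\nu\in L^2$, and Plancherel's theorem applies.

Conversely, suppose that $\nu\in L^2$, and let $A^nV=V$. As $\nu$ has compact support, its image in $\R^d/V$ has a density $f\in L^2$. Expand $\|f\|_2^2$ using self-affinity at level $n$, and keep only the pairs of words that agree modulo $V$. This gives
\[
 \|f\|_2^2\ge\frac{\PP(S_n-S_n'\in V)}{\Delta_n(V)}\|f\|_2^2,
\]
and so $\varrho\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $j\in\{1,2\}$ and suppose that $\dimaff(X)>jd$, that is, $\gamma=\sum_i|\det A_i|^j>1$. In the given basis, each non-zero entry of a product of $n$ matrices is a monomial of degree $n$ in finitely many numbers. So there are at most $Cn^C$ such products. One of them, $A'$, is shared by a set $W$ of words of length $n$ with
\[
 \#W\,|\det A'|^j\ge cn^{-C}\gamma^n.
\]

Append to these words a common word of bounded length that makes the product diagonal. Then append a power of the word given by regularity. For each pair of diagonal entries, at most one exponent makes their ratio a root of unity, so some exponent at most $d^2$ works for all pairs. For large $n$ we obtain a subsystem of $\#W$ maps with a common linear part $A$, such that $\#W|\det A|^j>1$ and every power of $A$ has distinct eigenvalues. Give these maps equal weights. The resulting measure $\nu$ is supported on $X$.

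A proper subspace invariant under a power of $A$ lies in a coordinate hyperplane. As there are no projective exact overlaps, $\varrho=(\#W|\det A|)^{-1}<1$. Condition (1) gives (i). Under condition (2), $A$ is a $p$-adic contraction for the given prime, which gives (ii). By Theorem~\ref{thm:B}, $\nu\in L^2$, and $X$ has positive volume.

If $j=2$, let $\nu'$ be the measure with the same digits and the matrix $A^2$. It has no overlaps in any coordinate, as one sees by interleaving words with a fixed letter. Since $\#W|\det A^2|>1$, Theorem~\ref{thm:B} gives $\nu'\in L^2$. Hence $\nu=\nu'*A_*\nu'$ has a continuous density, and $X$ has non-empty interior.
\end{proof}

\end{document}
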